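\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\znz}{\Z/n\Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bH}{\mathbf H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\Sorted}{\mathsf{Sorted}}
\newcommand{\Max}{\mathsf{Max}}
\newcommand{\Exc}{\mathsf{Exc}}

\title{The parking phase transition for activated random walks\\ on $\znz$ and on $\Z$}
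\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Activated random walk is the variant of the golf and parking models in which a particle that has settled is woken by the next one to visit it. We determine its near-critical scaling limit in dimension one, for every sleep rate. On $\znz$, with $\rho_cn-t\sqrt n$ uniformly placed particles, the sites that are never visited cut the cycle into blocks whose rescaled sizes converge to the standard additive coalescent, as in the Chassaing--Louchard theorem for parking. The odometer has order $n^{3/2}$ and converges to an explicit functional of the Brownian bridge. On $\Z$, for i.i.d.\ initial configurations of mean $\rho_c-\eps$ and variance $\sigma^2$, we obtain the corresponding limit, and we show that the mean number of jumps from a site is asymptotic to $\sigma^4/(6\eps^3)$. The sleep rate enters these limits only through the critical density $\rho_c$.
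\end{abstract}

\section{Introduction}

\subsection{Foreword}

In the golf model of Varin \cite{Var}, as in the parking process, balls walk on a graph until they find a free hole, and then keep it forever. On $\znz$ these models are exactly solvable. The remaining holes cut the cycle into blocks whose law does not depend on how the balls move, and macroscopic blocks appear when about $\sqrt n$ holes remain. In this window the block sizes converge to the additive coalescent, as Chassaing and Louchard \cite{CL} first proved for classical parking.

We ask how much of this picture survives without solvability. The natural test is \emph{activated random walk} (ARW), in which a settled particle is only asleep and may be woken again. Parking is the degenerate case of infinite sleep rate. At a finite sleep rate, the number of particles that an interval retains is random and depends on the whole history, and the critical density $\rho_c$ is not explicit. The behavior near $\rho_c$ is one of the main open problems on the model \cite{DRS,Rol}. Simulations place ARW in the Manna universality class, whose exponents differ from those of parking.

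We prove that, in dimension one and for independent initial positions, ARW has the parking phase transition at every sleep rate. It has the same critical window, the same limit for the blocks and the same limit for the odometer (Theorems \ref{thm:cycle} and \ref{thm:line}).

The reason is a separation of scales. The initial mass of $n$ sites fluctuates by $\sqrt n$, whereas their capacity is $\rho_cn+O(n^{1/2-\delta})$ for some $\delta>0$. This estimate is Theorem \ref{thm:key}, and its proof takes up most of the paper. It shows that the limit does not depend on the sleep rate, so that it can be identified on the solvable models.

\subsection{Definition of the model}

The graph is $\znz$ or $\Z$, and $\lambda\in(0,\infty]$ is fixed. Active particles perform simple symmetric random walks at rate $1$. A particle that is alone on its site falls asleep at rate $\lambda$, and it wakes up when another one arrives. All particles are initially active.

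\paragraph{Instructions and odometers.}
We use the Diaconis--Fulton representation (see \cite{Rol}). Let $q=\lambda/(1+\lambda)$, with $q=1$ if $\lambda=\infty$. Each site $x$ carries a sequence of independent fair instructions ``left'' or ``right''. Among the first $k$ of them, $\ell_x(k)$ point left and $r_x(k)$ point right. The site also carries independent Bernoulli$(q)$ \emph{marks} $\xi_x(k)$, $k\ge0$. The mark $\xi_x(k)$ is $1$ if a lone particle at $x$ falls asleep when exactly $k$ jumps have been made from $x$.

An initial configuration $\eta$ is an integer-valued function on the sites. Negative values are allowed, and count holes that absorb one particle each. An \emph{odometer} is a function $v$ with values in $\Z_{\ge0}$. It is \emph{stable at $x$} if
\begin{equation}\label{eq:stable}
\eta(x)+r_{x-1}(v(x-1))+\ell_{x+1}(v(x+1))-v(x)\le\xi_x(v(x)).
\end{equation}
The left side is the number of particles left at $x$, and the process makes a jump from $x$ whenever \eqref{eq:stable} fails. We let $\bv(x)$ be the total number of jumps made from $x$, and $\eta^\infty$ be the final configuration.

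The \emph{least action principle} states that $\bv$ is the smallest odometer that is stable everywhere, and is infinite if there is none. Indeed, when the process first tries to exceed a stable odometer $v$ at a site $x$, this site has emitted $v(x)$ particles and has received no more than $v$ prescribes, so no jump is possible.

On $\Z$, with i.i.d.\ Poisson initial configuration, $\bv$ is finite below a \emph{critical density} $\rho_c=\rho_c(\lambda)$ and infinite above it. The threshold is the same for all ergodic configurations of active particles \cite{RSZ}. For $\lambda=\infty$ we have $\rho_c=1$.

\paragraph{The limit objects.}
Let $w:\R\to\R$ be continuous, and suppose that $w(y)/y$ has a negative limit as $|y|\to\infty$. Let $I(y)=\int_0^yw$, and let $\hat I$ be the smallest concave majorant of $I$, which is of class $C^1$. We set
\[
U[w]=\hat I-I,\qquad Z[w]=\{y:U[w](y)=0\},\qquad \mu[w]=-\hat I'' .
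\]
In terms of the divisible sandpile \cite{LP} with excess mass $dw$, the function $U[w]$ is the odometer, $Z[w]$ is the set of points that do not topple, and the measure $\mu[w]$ is the unused capacity.

Let $\mathbf e$ be a standard Brownian excursion. For $\theta>0$, we let $\Exc(\theta)$ be the decreasing sequence of the lengths of the excursions of $(\mathbf e(y)-\theta y)_{0\le y\le1}$ above its running minimum. The process $(\Exc(e^{-\tau}))_{\tau\in\R}$ is the standard additive coalescent \cite{AP,Ber00a}.

\subsection{Model and main results on $\znz$}

We place particles at independent uniform sites of $\znz$. Let $\bH$ be the set of sites at which no particle is ever present. When $\lambda=\infty$, this is the set of remaining holes in the symmetric parking process. The \emph{blocks} are the connected components of the complement of $\bH$. We write $\Sorted(\bH)$ for the decreasing sequence of their sizes, and $\Max(\bH)$ for the largest one.

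\begin{theorem}[Critical window]\label{thm:cycle}
Let $\lambda\in(0,\infty]$. For $t>0$, start from the first $\lfloor\rho_cn-t\sqrt n\rfloor$ particles of an i.i.d.\ uniform sequence. Let $\mathbf b$ be a standard Brownian bridge, extended periodically, and let $w_t(y)=\sqrt{\rho_c}\,\mathbf b(y)-ty$. The following convergences hold in distribution as $n\to\infty$, each jointly for finitely many values of $t$.
\begin{enumerate}[$(i)$]
\item $n^{-3/2}\,\bv(\lfloor n\,\cdot\rfloor)\to2U[w_t]$ for the uniform topology.
\item Jointly with $(i)$, $\bH/n\to Z[w_t]$ for the Hausdorff distance on $\R/\Z$.
\item $\Sorted(\bH)/n\to\Exc(t/\sqrt{\rho_c})$ for the product topology.
\end{enumerate}
\end{theorem}

In particular, the total number of jumps divided by $n^{5/2}$ converges in distribution to $2\int_0^1U[w_t]$. The next theorem describes the two sides of the window.

\begin{theorem}[Outside the window]\label{thm:outside}
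Start with $N=N(n)$ uniform particles.
\begin{enumerate}[$(i)$]
\item If $(\rho_cn-N)/\sqrt n\to+\infty$, then $\Max(\bH)/n\to0$ in probability.
\item If $\limsup\,(\rho_cn-N)/\sqrt n\le0$, then $\Max(\bH)/n\to1$ in probability.
\item There is $\delta>0$ such that, if $N\ge\rho_cn+n^{1/2-\delta}$, then more than $\exp(n^\delta)$ jumps are made with probability tending to $1$. This holds for any initial positions.
\end{enumerate}
\end{theorem}

Both theorems are proved in Section \ref{sec:cycle}.

\subsection{Model and main results on $\Z$}

For small $\eps>0$, let $(\eta(x))_{x\in\Z}$ be i.i.d.\ integers with mean $\rho_c-\eps$. We assume that $\Var\eta(0)\to\sigma^2>0$ and that $\E|\eta(0)|^5$ stays bounded as $\eps\to0$.

\begin{theorem}\label{thm:line}
Let $\lambda\in(0,\infty]$, let $\mathbf B$ be a two-sided Brownian motion, and let $w(y)=\sigma\mathbf B(y)-y$. As $\eps\to0$,
\[
\eps^3\,\bv(\lfloor\eps^{-2}\,\cdot\rfloor)\longrightarrow2U[w]
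\]
in distribution, for the locally uniform topology. Moreover,
\[
\E[\bv(0)]\sim\frac{\sigma^4}{6\,\eps^3}.
\]
\end{theorem}

For Poisson configurations of density $\zeta<\rho_c$, this reads $\E[\bv(0)]\sim\rho_c^2/(6(\rho_c-\zeta)^3)$. The theorem is proved in Section \ref{sec:line}.

\begin{remark}
These results are compatible with the predictions for the Manna class, which should describe a finer scale. Simulations of the Oslo model \cite{GDM} suggest that the true order of our error $n^{1/2-\delta}$ is $n^{1/4}$. It was observed numerically in \cite{DAM} that the density fluctuations of a random initial condition change the apparent exponents.
\end{remark}

\subsection{Related models}

\subsubsection{The golf model with several holes per site}

When sites may contain several holes, the law of the remaining holes depends on the walk, and its description is left open in \cite[Section 1.6.2]{Var}. For symmetric walks we obtain it in the critical window.

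\begin{corollary}\label{cor:golf}
Place $N_{\sf b}$ balls and $N_{\sf h}$ holes at independent uniform sites of $\znz$, where $N_{\sf b}/n\to a>0$ and $(N_{\sf h}-N_{\sf b})/\sqrt n\to t>0$. Let $w(y)=\sqrt{2a}\,\mathbf b(y)-ty$, and rescale the cycle to length $1$. Then, in distribution, the set of remaining holes converges to $Z[w]$, their counting measure divided by $\sqrt n$ converges to $\mu[w]$, and the sorted block sizes converge to $\Exc(t/\sqrt{2a})$.
\end{corollary}

\subsubsection{Open questions}

Our value of $\delta$ is not explicit, and the optimal one is unknown. It is also natural to ask whether near-critical ARW and parking have the same limit in dimensions $2$ and $3$. Our proof uses the dimension in an essential way, through the operations of Section \ref{sec:paths}.

\subsubsection{Related models in the literature}

Fast and slow phases for ARW on the cycle were found by Basu, Ganguly, Hoffman and Richey \cite{BGHR}. Hoffman, Johnson and Junge \cite{HJJ} showed that they meet at $\rho_cn+o(n)$, as part of their proof of the density conjecture. The encoding of stable odometers by paths, and the superadditive definition of the density, are theirs. Our paths are a variant of their layer percolation in which negative particle numbers are allowed. Johnson and Richey \cite{JR} proved that $\E[\bv(0)]$ is finite below $\rho_c$, and Johnson, Junge and Meisel \cite{JJM} established heavy tails for stationary avalanches. Theorem \ref{thm:key} is in the spirit of the hyperuniformity conjectures of Levine and Silvestri \cite{LS}. Critical scaling limits were obtained for totally asymmetric walks \cite{CR} and on the complete graph \cite{JKM}.

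For $\lambda=\infty$, the order $\eps^{-3}$ of the mean odometer is due to Johnson, Junge, Lyu and Sivakoff \cite{JJLS}, up to a logarithm, and to Bou-Rabee and Panagiotis \cite{BP}, who compare parking with the divisible sandpile in every dimension. Marckert and Varin \cite{MV} extended the exact formulas of \cite{Var} to continuous masses, and we use one of their models in Section \ref{sec:fluid}. For Brownian $w$, the set $Z[w]$ was studied by Sinai \cite{Sin} and Bertoin \cite{Ber98,Ber00b} in connection with the Burgers equation and the additive coalescent.

The plan of the proof of Theorem \ref{thm:key} comes from the work of Basu, Sidoravicius and Sly \cite{BSS23,BSS26} on rotationally invariant first passage percolation (see also \cite{AB}). One works at record scales, shows that fluctuations are nondegenerate there, and deduces from many such scales that optimal paths are delocalized. A different variance estimate is needed here. A passage time is a Lipschitz function of the weights, whereas changing one mark of ARW can start a large avalanche. We deal with this through the identity in law \eqref{eq:loynes}, which is of the same kind as Loynes' formula for queues \cite{Loy}.

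\subsection{Contents of the paper}

\textbf{Section \ref{sec:key} proves the estimate on the capacity of an interval}, Theorem \ref{thm:key}. \textbf{Section \ref{sec:cycle} treats $\znz$}: first the odometer, then the unvisited sites, and finally the identification of the limit. \textbf{Section \ref{sec:line} treats $\Z$.} The appendix controls the noise of the jump instructions. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{The capacity of an interval}\label{sec:key}

\subsection{Stable odometers as paths}\label{sec:paths}

The points $(\ell_x(k),r_x(k))$, $k\ge0$, are the vertices of an up-right lattice path. We attach the mark $\xi_x(k)$ to the $k$th vertex. The vertices with first coordinate $j$ form the \emph{cell} $j$. They are the points $(j,r)$ with $R_x(j)\le r\le R_x(j+1)$, where $R_x(0)=0$ and the increments of $R_x$ are geometric on $\Z_{\ge0}$ with mean $1$. The cells are i.i.d., and we add independent ones for $j<0$. We call this two-sided sequence the \emph{column} $x$.

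A \emph{state} is a pair $(u,s)\in\Z^2$, made of a \emph{height} and a \emph{slope}. A \emph{trajectory} on $[x,y]$ is a sequence of states $(u_z,s_z)_{x\le z\le y}$ such that $(u_{z-1}+s_{z-1},u_z)$ is a vertex of column $z$ for $x<z\le y$. It is an \emph{$\eta$-path} if, writing $\xi_z$ for the mark of this vertex,
\begin{equation}\label{eq:path}
s_z-s_{z-1}\le\xi_z-\eta(z)\qquad(x<z\le y).
\end{equation}
An odometer $v$ defines the trajectory $u_x=r_x(v(x))$, $s_x=\ell_{x+1}(v(x+1))-u_x$. Then $v(x)=u_{x-1}+s_{x-1}+u_x$, and $\eta(x)+s_x-s_{x-1}$ particles are left at $x$. Thus \eqref{eq:path} is the stability condition \eqref{eq:stable}. Conversely, an $\eta$-path that uses only cells of nonnegative index defines a stable odometer.

\begin{theorem}\label{thm:key}
There exist $\rho\in[q,1]$, $\delta\in(0,1/10)$ and $C$ with the following property. Fix $n$, a configuration $\eta$ and a state $(u,s)$ at $0$, and let $W(x)=\sum_{y=1}^x(\eta(y)-\rho)$. With probability at least $1-C\exp(-n^\delta)$:
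\begin{enumerate}[$(i)$]
\item every $\eta$-path from $(u,s)$ satisfies $s_x+W(x)\le s+n^{1/2-\delta}$ for $0\le x\le n$;
\item some $\eta$-path from $(u,s)$ satisfies $|s_x+W(x)-s|\le n^{1/2-\delta}$ for $0\le x\le n$.
\end{enumerate}
\end{theorem}

We will see in Section \ref{sec:apriori} that $\rho=\rho_c$. The proof uses three operations on $\eta$-paths.

\begin{enumerate}[(P1)]
\item \emph{Changing the ends.} For $h\ge0$, the last state $(u,s)$ may be replaced by $(u,s-h)$, and the first state $(u,s)$ by $(u-h,s+h)$.

\item \emph{Minimum.} Given two $\eta$-paths, take at each site the minimum of the two values of $u$, and the minimum of the two values of $u+s$. The result is an $\eta$-path, whose slopes lie between the two original slopes. Indeed, two vertices of a column are comparable, and lowering the odometer at the neighbors of $x$ decreases the left side of \eqref{eq:stable}.

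\item \emph{Re-rooting.} Given a height $f_x$ and integers $(c_y)_{y\ge x}$, the \emph{flow line} with slopes $(c_y)$ is defined by $f_y=R_y(f_{y-1}+c_{y-1})$. Move the origin of each column $y>x$ to the vertex $(f_{y-1}+c_{y-1},f_y)$. The shift of the cells depends only on earlier columns, so the new columns are i.i.d., with the original law, and independent of the columns up to $x$. The map $(u_y,s_y)\mapsto(u_y-f_y,s_y-c_y)$ is a bijection from $\eta$-paths to paths in the new columns for the configuration $\eta(y)+c_y-c_{y-1}$.
\end{enumerate}

An \emph{initial state} is a state $(0,s)$ at $0$ with $s\le0$. Let $X_n\le n$ be the largest final slope of a $0$-path on $[0,n]$ from an initial state. The \emph{greedy path}, which takes the lowest vertex of each cell and adds its mark to the slope, shows that $X_n\ge0$ and $\E X_n\ge qn$. By (P1) and (P3), $\E X_n$ is superadditive. We define
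\[
\rho=\lim_n\E X_n/n=\sup_n\E X_n/n .
\]

In the rest of Section \ref{sec:key}, a \emph{path} is an $\eta$-path for $\eta(x)=\lfloor\rho x\rfloor-\lfloor\rho(x-1)\rfloor$. Its \emph{gain} is $\max_{y\le z}(s_z-s_y)$, which is at most its length. Let $Y_n$ be the largest final slope of a path on $[0,n]$ from an initial state. By (P3), $Y_n$ has the law of $X_n-\lfloor\rho n\rfloor$, so
\begin{equation}\label{eq:meanY}
|Y_n|\le n,\qquad \E Y_n\le1,\qquad \E Y_n=o(n).
\end{equation}
To \emph{recenter} at a state $(u,s)$ at $x$ is to re-root with $f_x=u$ and $c_y=s+\lfloor\rho(y-x)\rfloor-\lfloor\rho y\rfloor+\lfloor\rho x\rfloor$, which is $s-1$ or $s$. This gives an exact copy of the model seen from the origin.

Heights are close to sums of slopes, uniformly over trajectories. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:geom}
With probability at least $1-C\exp(-n^c)$, the following holds for all $B\in[1,n^5]$. Every trajectory on an interval $[x,y]\subseteq[0,n]$ with $|u_x|\le nB$ and $\max|s_z|\le B$ satisfies
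\[
\Big|u_y-u_x-\sum_{x\le z<y}s_z\Big|\le n^{1.01}\sqrt B .
\]
\end{lemma}

Since the maps $R_x$ are nondecreasing, a one-sided bound on the slopes gives the corresponding one-sided bound on the heights, by comparison with a flow line.

\paragraph{Convention.} In this section, we apply Lemma \ref{lem:geom} on intervals of some length $m$, with an accuracy $A\ge m^{0.3}$ on slopes and with $B=O(m^{0.1}A)$. The error on heights is then $o(mA)$. We therefore treat heights as integrals of slopes, and we ignore integer parts. Deterministic statements are made on the event of the lemma, whose failure probability is included in our bounds.

\paragraph{Sketch of the proof of Theorem \ref{thm:key}.}
We define a scale $\psi(n)$ at which paths of length $n$ are nearly concave and can be steered. At the scales where $\psi$ grows fast, we show that $Y_n\ge c\psi(n)$ with positive probability, so that $\Var Y_n\ge c\psi(n)^2$. A martingale with $k$ steps gives $\Var Y_n\le k\psi(n/k)^2$ up to logarithms of $k$, which corresponds to the exponent $1/2$. This bound improves if the position of an optimal path at $x$ cannot be predicted from the columns to the left of $x$. If the exponent were close to $1/2$, paths with a large gain would exist at many scales, and we show that they prevent such a prediction.

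\subsection{The scale function}

A \emph{slab} is an interval $[x,x+m]$. Paths on it depend only on the columns $x+1,\dots,x+m$. A \emph{line} is an affine function $\cL$. The \emph{box of size $B$} around $\cL$ is the set of states $(u,s)$ at sites $y$ of the slab with $|u-\cL(y)|\le mB$ and $|s-\cL'|\le B$. A set of states is \emph{$A$-good} on the slab if:
\begin{enumerate}[(G1)]
\item every path on a subinterval of the slab that is contained in the set has gain at most $A$;
\item every state $(u,s)$ of the set lies on a path across the whole slab with all slopes in $[s-A,s+A]$. We call it a \emph{straight path} through this state.
\end{enumerate}
Let $\beta(m,A)$ be the probability that the box of size $10A$ around $0$ is not $A$-good on $[0,m]$. It vanishes for $A\ge m$.

All the boxes that we test at a level $A$ lie in the box of size $m^{0.1}A$ around $0$, in accordance with the convention. For such a box, of size $B\ge A\ge m^{0.3}$, on any slab of length $m$,
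\begin{equation}\label{eq:cover}
\P(\text{the box is not $2A$-good})\le C(B/A)^2\beta(m,A)+C\exp(-m^c).
\end{equation}
To see this, take $C(B/A)^2$ lines such that every state of the box is within $mA$ in height and $A$ in slope of one of them, and recenter at the left end of each. A path with gain larger than $2A$ contains a minimal one, whose slopes lie in an interval of length $2A+1$. This minimal path lies in one of the recentered boxes of size $10A$. These boxes also provide the straight paths.

For a small constant $\beta_0$, let $\psi_0(m)$ be the least integer $A\ge m^{0.4}$ such that $\beta(m,A')\le\beta_0$ for all $A'\ge A$. For real $n\ge1$, set
\[
\psi(n)=\sup_m\psi_0(m)\min\{(n/m)^{0.4},\,n/m\},\qquad\varphi(n)=\psi(n)/n^{0.4}.
\]
Then $n^{0.4}\le\psi(n)\le n$, the function $\varphi$ is nondecreasing, and $\psi(n)/n$ is nonincreasing.

\begin{lemma}\label{lem:tail}
One can choose $\gamma>0$, $r_0\ge1$ and $\beta_0=\exp(-r_0^\gamma)$ so that $\beta(m,r\psi(m))\le\exp(-r^\gamma)$ for all $m$ and $r\ge1$. Consequently, for $B\ge A\ge2\psi(m)$, a box of size $B$ fails to be $A$-good with probability at most $C(B/A)^2\exp(-(A/2\psi(m))^\gamma)$.
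\end{lemma}

\begin{proof}
Cut $[0,m]$ into $M=400$ slabs of nearly equal lengths $m'$. Suppose that the box of size $30A$ is $A/2$-good on each of them, and $A/(2M)$-good on all but one. Adding gains and concatenating straight paths, we see that the box of size $10A$ is $A$-good on $[0,m]$. By \eqref{eq:cover} and the independence of the slabs,
\[
\beta(m,A)\le C\max_{m'}\big(\beta(m',A/4)+\beta(m',A/4M)^2\big)+C\exp(-m^c).
\]
Take $\gamma=\min(1/10,c/2)$ and $A=r\psi(m)$. We may assume that $r\le m$. Since $\psi(m')\le\psi(m)/8$, induction on $m$ bounds the right side by
\[
C\exp(-(2r)^\gamma)+C\exp(-2(r/200)^\gamma)+C\exp(-r^c).
\]
As $200^\gamma<2$, this is at most $\exp(-r^\gamma)$ when $r$ exceeds a constant $r_0$, which does not depend on $\beta_0$. For $1\le r\le r_0$, the bound follows from the definition of $\psi_0$. The last statement follows from \eqref{eq:cover}.
\end{proof}

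A slab is \emph{$A$-regular at $\cL$} if, for every \emph{level} $A'=2^iA$ with $i\ge0$, the box of size $100A'$ around $\cL$ is $A'$-good. By Lemma \ref{lem:tail}, this fails with probability at most $C\exp(-(A/2\psi(m))^\gamma)$.

\begin{lemma}\label{lem:reg}
Let a slab of length $m$ be $A$-regular at $\cL$.
\begin{enumerate}[$(a)$]
\item If the slopes of a path stay within $D$ of $\cL'$, and its height comes within $m(10A+D)$ of $\cL$, then its gain is at most $\max(A,D/20)$. This uses only {\rm(G1)}.
\end{enumerate}
Let $(u,s)$ be within $10mA$ of $\cL$ in height and within $10A$ in slope. Let $d\ge0$ and $E=9(A+d/m)$.
\begin{enumerate}[$(a)$,start=2]
\item A path across the slab starting at $(u,s)$ has slopes at most $s+A$. Its last state is also the last state of a path starting at height $u-d$ with slope at most $s+E$.
\item A path across the slab ending at $(u,s)$ has slopes at least $s-A$. Its first state, possibly with a lower slope, is the first state of a path ending at height $u-d$ with slope at least $s-E$.
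\end{enumerate}
\end{lemma}

\begin{proof}
For $(a)$, use (G1) at the smallest level $A'\ge D/40$. For $(b)$, a path stopped when its slope first exceeds $s+A$ would have a gain $g>A$ and slopes within $12g$ of $\cL'$, contradicting $(a)$. Next, take a level $A'$ between $A+d/m$ and twice this number. A straight path through $(u-d,s+4A')$ ends with a larger height and a larger slope than the given path. Their minimum (P2) is the required path. The proof of $(c)$ is the same, with a straight path ending at $(u-d,s-4A')$.
\end{proof}

If $[0,n]$ is $A$-regular at $0$, then $(a)$ shows that paths from initial states have slopes at most $A$, and (G2) gives $|Y_n|\le A$. Hence
\begin{equation}\label{eq:moment}
\E Y_n^4\le C\psi(n)^4 .
\end{equation}
Our goal is to prove that $\psi(n)=O(n^{1/2-\delta_0})$ for some $\delta_0>0$. In Sections \ref{sec:lucky} to \ref{sec:deloc} we may therefore assume that $\varphi(n)\to\infty$.

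\subsection{Paths with a positive gain}\label{sec:lucky}

We say that $n$ is a \emph{record} if $\psi_0(n)\ge\psi(n)/2$. Given $\kappa>0$, we say that a scale $j$ is \emph{lucky} if the following \emph{lucky event} has probability at least $\kappa$: some path on $[0,j]$ from an initial state stays in the box of size $\psi(j)/\kappa$ around $0$, and has final slope at least $\kappa\psi(j)$. By \eqref{eq:meanY}, large lucky scales satisfy
\begin{equation}\label{eq:varlow}
\Var Y_j\ge\kappa^3\psi(j)^2/2 .
\end{equation}

\begin{lemma}\label{lem:lucky}
There is $\kappa>0$ such that $[\kappa n,n]$ contains a lucky scale for every large record $n$.
\end{lemma}

\begin{proof}
It suffices to find $\kappa'>0$ such that, for every large record $n$, some $j\le n$ satisfies $\P(Y_j\ge\kappa'\psi(n))\ge\kappa'$. Indeed, for a constant $K$, the slab $[0,j]$ is $K\psi(j)$-regular at $0$ with probability at least $1-\kappa'/2$. By Lemma \ref{lem:reg}$(a)$, a path from an initial state to a positive slope then has all its slopes bounded by $K\psi(j)$. It stays in the box of size $2K\psi(j)$, and $\kappa'\psi(n)\le K\psi(j)$ gives $j\ge(\kappa'/K)^{5/2}n$.

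Suppose that there is no such $\kappa'$. Then, along a sequence of records,
\begin{equation}\label{eq:noluck}
\max_{j\le n}\P(Y_j\ge\theta\psi(n))\to0\qquad\text{for every }\theta>0 .
\end{equation}
In this proof we measure lengths in units of $n$, slopes in units of $\psi(n)$ and heights in units of $n\psi(n)$. Since $\psi(hn)\le h^{0.4}\psi(n)$ for $h\le1$, Lemma \ref{lem:tail} shows that, with probability tending to $1$ as $n\to\infty$ and then $h\to0$,
\begin{equation}\label{eq:small}
\text{a given bounded set of states is $h^{0.3}$-good on all slabs of length at most $h$.}
\end{equation}

\paragraph{Step 1:} \emph{The largest gain of a path in a given bounded set tends to $0$ in probability.}

It suffices to consider paths of length at most $1$. Suppose that one of them has gain $\theta$, and that \eqref{eq:small} holds for a larger set and a small $h$. Then it has a subpath with both ends in $h\Z$, along which the slope increases by $\theta/2$ or more. Let $(u,s)$ be its first state. Choose $u'\in h^{1.3}\Z$ in $[u-h^{1.3},u]$ and $s'\in h^{0.3}\Z$ in $[s+4h^{0.3},s+5h^{0.3}]$. A straight path from $(u',s')$ overtakes the subpath within length $h$. By (P2), some path from height $u'$ and slope at most $s'$ ends with slope at least $s'+\theta/4$. For fixed $h$ there are boundedly many choices of $u'$, $s'$ and of the two ends. Each has vanishing probability, by recentering and \eqref{eq:noluck}.

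\paragraph{Step 2:} \emph{For every $\theta>0$, with probability tending to $1$, some path on $[0,1]$ stays in the box of size $\theta$ around $0$.}

Suppose that this probability is at most $p<1$ along a subsequence. We show that slopes then decrease linearly, against the definition of $\rho$. For a large integer $M$, set
\[
M_i=2^iM,\qquad L_0=M,\qquad L_{i+1}=M_i^5L_i,\qquad\theta_i=M^{-3}(1+2^{-i}).
\]
Let $Q_i$ be the box of size $M_iL_i$ around $0$ on $[0,L_i]$. Let $E_i$ be the event that some path across $[0,L_i]$ stays in $Q_i$ and has a total slope increment larger than $-\theta_iL_i$. We claim that, for $M$ and then $n$ large,
\begin{equation}\label{eq:Ei}
\P(E_i)\le M_i^{-100}\qquad\text{for all }i\ge0 .
\end{equation}

By Step 1, with probability $1-o(1)$ the slopes of a path realizing $E_0$ vary by at most $3M^{-2}$. The path thus stays within $\theta/2$, in height and slope, of one of $M^C$ fixed lines. For a given line, the $M$ unit slabs are independent, and each contains such a piece of path with probability at most $p+o(1)$. Hence $\P(E_0)\le M^Cp^M+o(1)$, which gives the case $i=0$.

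Now cut $[0,L_{i+1}]$ into $M_i^5$ slabs of length $L_i$. Since $\log L_i$ grows like $i^2$, any fixed power of $M_i$ is smaller than $nL_i$ for all $i$ when $n$ is large, so our convention applies. As $\psi(nL_i)\le L_i\psi(n)$, the box $Q_{i+1}$ is $M_iL_i/10$-good on all these slabs, except with probability $CM_i^{25}\exp(-(M_i/20)^\gamma)$. Assume that it is. If a path in $Q_{i+1}$ has an increment larger than $-\theta_iL_i+1/\psi(n)$ on one of the slabs, then its slopes vary there by at most $M_iL_i/4$. It thus realizes one of $CM_i^{20}$ fixed recentered copies of $E_i$. By independence, this happens on two different slabs with probability at most $(CM_i^{25}\P(E_i))^2\le CM_i^{-150}$. Otherwise every path across $Q_{i+1}$ has an increment at most
\[
(M_i^5-1)\big(-\theta_iL_i+1/\psi(n)\big)+M_iL_i\le-\theta_{i+1}L_{i+1}.
\]
This proves \eqref{eq:Ei}.

Fix $n$ and let $i\to\infty$. The slab $[0,L_i]$ is $M_iL_i/2$-regular at $0$ with probability tending to $1$. By Lemma \ref{lem:reg}$(a)$, a path from an initial state with final slope larger than $-M^{-3}L_i$ then stays in $Q_i$, and realizes $E_i$. In the original units, $\P(Y_m>-c_nm)\to0$ along $m=nL_i$, for some $c_n>0$. This contradicts \eqref{eq:meanY}.

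\paragraph{Step 3:} \emph{Any bounded set is $1/4$-good on $[0,1]$ with probability tending to $1$.}

Property (G1) is Step 1. For (G2), let $(u,s)$ be a state at $x\le1-h$. Among boundedly many lines, one passes between $h^{1.3}$ and $2h^{1.3}$ above this state, with a slope in $[s-6h^{0.3},s-5h^{0.3}]$. By Step 2, each of these lines is followed within $h^2$ by a path on $[0,1]$. The straight path through $(u,s)$ given by \eqref{eq:small} overtakes this path before $x+h$. By (P2), we get a path on $[x,1]$ from $(u,s)$ with slopes within $7h^{0.3}$ of $s$. For $x>1-h$, \eqref{eq:small} is enough. To continue to the left, we use in the same way a line with a slope in $[s+5h^{0.3},s+6h^{0.3}]$.

\paragraph{Conclusion:} By Step 3 and Lemma \ref{lem:tail}, $\beta(n,A)\le\beta_0$ for all $A\ge\psi(n)/4$. Since $\varphi(n)\to\infty$, we obtain $\psi_0(n)<\psi(n)/2$, and $n$ is not a record.
\end{proof}

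\subsection{An upper bound on the variance}\label{sec:var}

We fix a large integer $k$, and take $n$ large depending on $k$. Let
\[
\Lambda=(\log k)^{2/\gamma},\qquad A_0=\Lambda\psi(n),\qquad S=100A_0n/k .
\]
Let $x=in/k$ with $1\le i\le k$, and let $\cF_x$ be generated by the columns up to $x$. A state is \emph{reachable} if it ends a path from an initial state. It is \emph{feasible} if it starts a path that ends at $n$ with a nonnegative slope. Let $a(u)$ be the largest slope of a reachable state of height $u$ at $x$, and $b(u)$ the smallest slope of a feasible one. Set
\[
T=\max_u\,(a(u)-b(u)),
\]
and let $u^*$ be the smallest maximizer. Then
\begin{equation}\label{eq:loynes}
\text{given $\cF_x$, the variables $T$ and $Y_n$ have the same law.}
\end{equation}
Indeed, $Y_n\ge r$ means that some reachable state $(u,s)$ at $x$ starts a path with final slope at least $r$. Re-root the columns after $x$ along the flow line of constant slope $r$ from height $0$. The event becomes that $(u,s-r)$ is feasible for some $u$ and some $s\le a(u)$, that is, $T\ge r$.

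We define
\[
\alpha_i=\max\{\P(u^*\in J\mid\cF_x):J\text{ an interval of length }S\}.
\]

Call a line \emph{admissible} if $|\cL'|\le k\psi(n)$ and $|\cL(0)|\le3kn\psi(n)$. Let $\cE$ be the event that the conclusion of Lemma \ref{lem:geom} holds, and that every slab in $[0,n]$ of length $m\ge n/k^5$ is $\Lambda\psi(m)$-regular at every admissible line. Each of these slabs lies in one of $Ck^5$ fixed slabs, at most four times longer. The boxes needed at a level $A'$ lie in the box of size $k^{20}A'$ around $0$. Hence Lemma \ref{lem:tail} gives
\[
\P(\cE^c)\le k^{-100}.
\]

Let $\pi^-$ be a path from an initial state to $(u^*,a(u^*))$, and $\pi^+$ a path showing that $(u^*,b(u^*))$ is feasible. Then
\begin{equation}\label{eq:bounded}
\text{on $\cE$, the slopes of $\pi^-$ and $\pi^+$ are bounded by $10A_0$ in absolute value.}
\end{equation}
To check this, follow a straight path from $(0,0)$ up to $x$, and start another one from the same height with slope $A_0$. This shows that $T\ge-3A_0$. If $D$ is the largest absolute value of the slopes of $\pi^\pm$, their gains therefore add up to at least $D-3A_0$. By Lemma \ref{lem:reg}$(a)$, they add up to at most $2\max(A_0,D/20)$.

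\begin{lemma}\label{lem:var}
For $k$ large, and $n$ large depending on $k$,
\[
\Var Y_n\le C\Lambda^2\psi(n/k)^2\Big(1+\sum_{i=1}^k\E\alpha_i\Big).
\]
\end{lemma}

\begin{proof}
Let $m=n/k$ and $A=\Lambda\psi(m)$. The variance is the sum over $i$ of $\E\Var(V\mid\cF_{x-m})$, where $V=\E[Y_n\mid\cF_x]=\E[T\mid\cF_x]$.

Regard the cell $j$ of column $y$ as the parent of the cells $R_y(j),\dots,R_y(j+1)-1$ of column $y+1$. The slab $[x-m,x]$ is then an i.i.d.\ sequence of marked Galton--Watson trees, rooted at the cells of its first column. Group the trees with roots in $[gS,(g+1)S)$ for $-k\le g<k$, and put the others in two infinite groups. The boundaries of the groups are flow lines of slope $0$, so they are horizontal up to a negligible error. We resample one group, and use primes for the new quantities. We work on $\cE\cap\cE'$.

First, we always have $T'\ge T-50A$. Let $(u_0,s_0)$ be the state of $\pi^-$ at $x-m$, and let $c_*=(u^*-u_0)/m$. Lemma \ref{lem:reg} gives $s_0\ge c_*-2A$ and $a(u^*)\le c_*+2A$. So $(u_0,c_*-2A)$ is reachable. A straight path from this state in the new slab ends at a height $u\in[u^*-4mA,u^*]$, with slope at least $a(u^*)-5A$. By Lemma \ref{lem:reg}$(b)$ on the next slab, $b(u)\le b(u^*)+45A$. (If $x=n$, then $b=0$.)

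Suppose next that the resampled group is infinite, or that $|u^*-gS|>3S$. By \eqref{eq:bounded}, the height of $\pi^-$ varies by at most $S/5$ in the slab, so $\pi^-$ stays on one side of the group. The cells on that side are only renumbered. Thus $\pi^-$ persists, with the same state at $x-m$ and the same slopes. By Lemma \ref{lem:geom} in both environments, it ends at a height $u'=u^*+o(n\psi(n))$. Let $u=\min(u',u^*)$, and apply Lemma \ref{lem:reg}$(b)$ and $(c)$ on the slabs of length $n/k^5$ on each side of $x$. We get
\[
T'\ge a'(u)-b(u)\ge T-C\Lambda\psi(n/k^5)\ge T-CA/k .
\]

Averaging over the columns after $x$, we obtain
\[
V-V'\le50A\,\P(|u^*-gS|\le3S\mid\cF_x)+CA/k+\mathrm{Err},
\]
where the first term is absent for the infinite groups, and $\mathrm{Err}$ is a conditional expectation of $|T-T'|\mathbf 1_{(\cE\cap\cE')^c}$. By \eqref{eq:moment} and \eqref{eq:loynes}, $\E[\mathrm{Err}^2]\le Ck^{-50}\psi(n)^2\le Ck^{-48}A^2$. The squares of the conditional probabilities add up to at most $C\alpha_i$. The Efron--Stein inequality now gives
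\[
\E\Var(V\mid\cF_{x-m})\le\sum_{\text{groups}}\E(V-V')_+^2\le CA^2(\E\alpha_i+1/k).\qedhere
\]
\end{proof}

The trivial bound $\alpha_i\le1$ already limits the growth of $\psi$.

\begin{corollary}\label{cor:growth}
There is a constant $C$ such that:
\begin{enumerate}[$(i)$]
\item for every large $n$, some lucky scale $j\le Cn$ satisfies $\varphi(n)\le C\varphi(j)$;
\item for every $K\ge1$, we have $\varphi(Kn)\le CK^{0.15}\varphi(n)$ for all large $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:varlow} and Lemma \ref{lem:var}, there is $k_0\ge10$ such that, for each $k\ge k_0$,
\begin{equation}\label{eq:crude}
\psi(j)\le k^{0.55}\psi(j/k)\qquad\text{for all large lucky }j .
\end{equation}
Choose $m$ with $\psi(n)\le2\psi_0(m)\min\{(n/m)^{0.4},n/m\}$. The monotonicity properties of $\psi$ show that $m$ is a record and that $\varphi(n)\le2\varphi(m)$, so $m$ is large. Lemma \ref{lem:lucky} gives a lucky $j\in[\kappa m,m]$, and $\varphi(m)\le C\varphi(j)$. If $j\ge k_0n$, then
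\[
\psi(j/k_0)\le\frac{j}{k_0}\frac{\psi(n)}{n}\le\frac{2j}{k_0}\frac{\psi(m)}{m}\le\frac{2\psi(j)}{k_0},
\]
contradicting \eqref{eq:crude}. This proves $(i)$. For $(ii)$, let $j$ be given by $(i)$ for $Kn$. If $j\le k_0n$, then $\varphi(j)\le C\varphi(n)$. Otherwise, apply \eqref{eq:crude} with $k=\lceil j/n\rceil\le CK$.
\end{proof}

\subsection{The maximizer is not predictable}\label{sec:deloc}

\begin{lemma}\label{lem:deloc}
Let $c_0>0$, let $k$ be large depending on $c_0$, and let $n$ be large depending on $k$. Suppose that $[nk^{-0.4},nk^{-0.1}]$ contains $r\ge c_0\log k$ lucky scales whose successive ratios are at least $2$. Then
\[
\E\alpha_i\le2\exp(-\sqrt{\log k})\qquad\text{for }k^{0.95}\le i\le k-k^{0.95}.
\]
\end{lemma}

The idea is to beat all the heights in a given interval by a competitor located below it. The left side reaches this competitor at a small cost. At each lucky scale, the right side has a fixed chance of giving it a much larger advantage.

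\begin{proof}
We choose a large integer $N$, depending on $c_0$ but not on $k$. To each of the lucky scales $j$ we associate
\[
L=N^{1.3}j,\qquad A=N^{0.9}\psi(j).
\]
By Corollary \ref{cor:growth}$(ii)$, $A\ge N^{0.1}\psi(10L)$. We have $[x-10L,x+L]\subseteq[0,n]$. Moreover $j\psi(j)\ge k^{-0.8}n\psi(n)$, so $S\le j\psi(j)/\Lambda^3$.

\paragraph{Step 1: the left side.} \emph{With probability at least $1-1/k$, for every admissible line $\cL$, at least half of the scales are such that $[x-10L,x]$ is $A$-regular at $\cL$.}

Let $m_1<\dots<m_r$ be the lengths $10L$, let $A_1,\dots,A_r$ be the corresponding levels, and let $m_0=0$. Every admissible line is within $m_1A_1$ in height at $x$, and within $A_1$ in slope, of one of $k^C$ fixed lines. Fix one of them.

For $f\le e$, let $\omega=m_e/m_f\ge2^{e-f}$. Consider the boxes of size $300A'$ around this line on $[x-m_e,x]$, for the levels $A'=2^lA_e$. We say that $f$ \emph{spoils} $e$ if one of them is not $A'\omega^{-0.2}/8$-good on $[x-m_f,x-m_{f-1}]$. Since $\sum_f\omega^{-0.2}<8$, concatenation shows that a scale that is not spoiled has the required regularity for all the nearby admissible lines. By Lemma \ref{lem:tail}, $f$ spoils $e$ with probability at most
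\[
\sum_{l\ge0}C\omega^{2.4}\exp\big(-(2^lN^{0.1}\omega^{0.2}/16)^\gamma\big)\le\exp(-2\theta(e-f+1)),
\]
where $\theta\ge2$ is as large as we wish if $N$ is large. The numbers $\nu_f$ of scales spoiled by $f$ are independent, and $\E\exp(\theta\nu_f)\le2$. Hence $\P(\sum_f\nu_f\ge r/2)\le2^r\exp(-\theta r/2)$. For $\theta$ large, a union bound over the $k^C$ lines concludes.

\paragraph{Step 2: the trials.}
We condition on $\cF_x$, assume the event of Step 1, and fix an interval $J$ of length $S$. Let $u_0$ maximize $a$ on $J$. By \eqref{eq:bounded}, we may assume that $|a(u_0)|\le10A_0$ and $|u_0|\le20nA_0$, since otherwise $\cE\cap\{u^*\in J\}$ is empty. Apply Step 1 to the line through $u_0$ at $x$ with slope $a(u_0)$. Among the scales it provides, keep $(\log k)^{3/4}$ with successive ratios at least $\Lambda^4$. For each of them, we define a trial on $[x_0,x_2]$, where
\[
x_0=x+j/\Lambda^3,\qquad x_1=x_0+Nj,\qquad x_2=x+L .
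\]
These slabs are disjoint for different scales.

For a state $(u,s)$ at $x_2$, write $c(u)=(u-u_0)/L$. Call it a \emph{candidate} if it is feasible and $-20A_0\le c(u)\le s\le20A_0$. Let $(\hat u,\hat s)$ be a candidate minimizing $2s-c(u)$, or the state $(u_0,0)$ if there is none. It depends only on $u_0$ and on the columns after $x_2$. Set
\[
\Delta=\hat s-c(\hat u)\ge0,\qquad\bar s=\hat s+\Delta=2\hat s-c(\hat u).
\]
Let $\hat\cL$ be the line of slope $\hat s$ through $\hat u$ at $x_2$, and $\bar\cL$ the line of slope $\bar s$ through $u_0$ at $x$. Both are admissible. We have $\hat\cL(x)=u_0-L\Delta$, and $\hat\cL\le\bar\cL$ to the right of $x$. The trial \emph{succeeds} if the following three events occur.
\begin{enumerate}[(T1)]
\item Recenter at the state of height $\hat\cL(x_0)-10LA$ and slope $\hat s-\kappa N\psi(j)/2$ at $x_0$. The lucky event occurs. Recenter at the end of a path realizing it, chosen by a fixed rule. The lucky event occurs again, and so on, $N$ times in all.
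\item The slab $[x_1,x_2]$ is $A$-regular at $\hat\cL$ and at $\bar\cL$.
\item On $[x_0,x_1]$, property (G1) holds at every level $A'=2^lA$ for the box of size $100A'$ around $\bar\cL$.
\end{enumerate}
By (P1), the paths in (T1) form a single path on $[x_0,x_1]$, which we call the \emph{chain}. Its final slope is at least $\hat s+\kappa N\psi(j)/3$. The boxes that it uses stay within $CN^2j\psi(j)$ of $\hat\cL-10LA$, and this distance is much smaller than $LA=N^{2.2}j\psi(j)$.

We claim that, given the columns after $x_2$, the trial succeeds with probability at least $\kappa^N/2$. The event (T1) has probability at least $\kappa^N$. The event (T2) is independent of it, and has probability close to $1$ for $N$ large. It remains to show that (T3) is likely given (T1).

For a level $A'\ge N^{1.05}\psi(j)$, it suffices that the box be $A'/N$-good on each of the $N$ slabs of length $j$. Given the previous steps, each step of the chain succeeds with the same probability, which is at least $\kappa$. So conditioning on (T1) multiplies the probability of an event depending on one of these slabs by at most $1/\kappa$. By Lemma \ref{lem:tail}, the total conditional failure probability of these levels is small for $N$ large.

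At the other levels, the boxes stay within $100N^{2.05}j\psi(j)$ of $\bar\cL$, which is again much smaller than $LA$. Recenter at the state of height $\bar\cL(x_0)-5LA$ and slope $\bar s$ at $x_0$. We discard the event on which Lemma \ref{lem:geom} fails, whose probability tends to $0$ as $n\to\infty$. Then (T1) is determined by the cells of negative index. Property (G1) for our boxes follows from (G1), with $A'-1$ in place of $A'$, for boxes twice as large in the recentered coordinates, and this is determined by the cells of nonnegative index. The two families of cells are independent, so Lemma \ref{lem:tail} applies again. The claim follows.

Revealing the columns from right to left, we see that all the trials fail with probability at most $(1-\kappa^N/2)^{(\log k)^{3/4}}\le\exp(-\sqrt{\log k})$.

\paragraph{Step 3: on $\cE$, a successful trial implies that $u^*\notin J$.}
Suppose that $u^*\in J$. Let $(u,s)$ be the state of $\pi^+$ at $x_2$. If $s\ge c(u)$, it is a candidate, by \eqref{eq:bounded}. Otherwise, raising its slope to $c(u)$ by (P1) gives a candidate, with a negligible change of height. So $(\hat u,\hat s)$ is feasible, and
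\begin{equation}\label{eq:cand}
\bar s\le\max\{c(u),\,2s-c(u)\}+A .
\end{equation}

We first show that
\begin{equation}\label{eq:blow}
b(u^*)\ge\bar s-100A .
\end{equation}
Suppose not. Consider an initial segment of $\pi^+$ in $[x,x_2]$, and let $D>100A$ be the largest distance of its slopes from $\bar s$. Its gain is at most $3D/20$. This follows from Lemma \ref{lem:reg}$(a)$ on the three slabs $[x,x_0]$, $[x_0,x_1]$ and $[x_1,x_2]$, using $\cE$, (T3) and (T2) respectively. The slope of $\pi^+$ thus never exceeds $\bar s-50A$ on $[x,x_2]$, since this would require a gain of at least $D/2$. Hence $c(u)\le\bar s-49A$. For the whole segment, the smallest slope is $\bar s-D$, so $s\le\bar s-17D/20$ and $c(u)\ge\bar s-D-A$. Then $2s-c(u)\le\bar s-69A$, and \eqref{eq:cand} is violated.

We now build the competitor. By (T2), a straight path through $(\hat u,\hat s)$ gives a feasible state at $x_1$, within $2LA$ in height and $A$ in slope of $\hat\cL$. The chain ends below this state, by at most $13LA$. By Lemma \ref{lem:reg}$(b)$, there is a feasible state at the final height of the chain with slope at most $\hat s+CA$. For $N$ large, this is less than the final slope of the chain. So the first state of the chain is feasible. On $\cE$, we can extend it back to $x$ by a straight path, at the level $\Lambda\psi(j/\Lambda^3)\le\psi(j)$. We obtain a height $u_1\in[u_0-L\Delta-11LA,\,u_0]$ with
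\[
b(u_1)\le\hat s-\kappa N\psi(j)/2+A .
\]
By Lemma \ref{lem:reg}$(c)$ on $[x-10L,x]$, we have $a(u_1)\ge a(u_0)-\Delta-20A$. Therefore, for $N$ large,
\[
a(u_1)-b(u_1)\ge a(u_0)-\bar s+\kappa N\psi(j)/2-21A>a(u_0)-\bar s+100A\ge a(u^*)-b(u^*),
\]
by \eqref{eq:blow}. This contradicts the definition of $u^*$.

\paragraph{Conclusion:} On the event of Step 1, $\alpha_i\le\exp(-\sqrt{\log k})+\P(\cE^c\mid\cF_x)$. The lemma follows by taking expectations.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

Let $k$ be a large constant and $\delta_0=1/\log k\le0.01$. We claim that $\psi(n)=O(n^{1/2-\delta_0})$. Suppose not. Then $\varphi\to\infty$, and there are arbitrarily large $n_0$ at which $\psi(m)/m^{1/2-\delta_0}$ attains its maximum over $m\le n_0$. Let $n\le Cn_0$ be the lucky scale that Corollary \ref{cor:growth}$(i)$ associates to $n_0$. Since $\varphi(n_0)\le C\varphi(n)$, the choice of $n_0$ forces $n\ge cn_0$. Hence, with constants that do not depend on $k$,
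\begin{equation}\label{eq:peak}
\psi(m)\le C(m/n)^{1/2-\delta_0}\psi(n)\qquad(m\le n).
\end{equation}

By \eqref{eq:peak}, $\varphi(nk^{-0.4})\le Ck^{-0.036}\varphi(n)$. By Corollary \ref{cor:growth}$(ii)$, $\varphi(nk^{-0.1})\ge ck^{-0.015}\varphi(n)$. On the other hand, $\varphi$ grows by a bounded factor on a dyadic interval, and also between two consecutive lucky scales, by Corollary \ref{cor:growth}$(i)$. The hypothesis of Lemma \ref{lem:deloc} therefore holds, with $c_0$ independent of $k$. Combining this lemma with \eqref{eq:varlow}, Lemma \ref{lem:var} and \eqref{eq:peak}, we get
\[
\tfrac12\kappa^3\psi(n)^2\le\Var Y_n\le C\Lambda^2k^{2\delta_0}\big(k^{-0.05}+\exp(-\sqrt{\log k})\big)\psi(n)^2 .
\]
Since $k^{2\delta_0}=e^2$ and $\Lambda$ is a power of $\log k$, this is false for $k$ large. The claim is proved.

By Lemma \ref{lem:tail}, the slab $[0,n]$ is $n^{1/2-\delta_0/2}$-regular at $0$, except with probability $C\exp(-n^c)$. Paths from $(0,0)$ then have slopes at most $n^{1/2-\delta_0/2}$, and one of them is straight. For a general configuration $\eta$ and a general state $(u,s)$, re-root with $f_0=u$ and $c_x=s+\lfloor\rho x\rfloor-\sum_{y=1}^x\eta(y)$. This turns $\eta$-paths from $(u,s)$ into paths from $(0,0)$ with slopes $s_x+W(x)-s+O(1)$. The theorem follows for $\delta$ small enough. \qed

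\section{Activated random walk on $\znz$}\label{sec:cycle}

We lift the configuration and the instructions periodically to $\Z$. The function $W$ is defined on $\Z$ by $W(0)=0$ and $W(x)-W(x-1)=\eta(x)-\rho$. We work with $\rho$, whose identification with $\rho_c$ in Section \ref{sec:apriori} is independent of the results below.

Exchanging left and right turns the state $(u,s)$ into $(u+s,-s)$ and preserves the law of the instructions. So Theorem \ref{thm:key} and Lemma \ref{lem:geom} also hold towards the left, with their own added cells. In both directions, the paths given by Theorem \ref{thm:key}$(ii)$ keep $s_x+W(x)$ nearly constant. The added cells play no role once we have checked that a path stays nonnegative.

\subsection{Convergence of the odometer}

\begin{proposition}\label{prop:odo}
Consider deterministic configurations on $\znz$ such that $W(\lfloor n\,\cdot\rfloor)/\sqrt n$ converges locally uniformly to a continuous function $w$ with $w(1)<0$. Then, in probability and uniformly in $y\in[0,1]$,
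\[
n^{-3/2}\,\bv(\lfloor ny\rfloor)\to2U[w](y),\qquad n^{-1/2}\sum_{x=1}^{\lfloor ny\rfloor}(\rho-\eta^\infty(x))\to\mu[w]([0,y]).
\]
\end{proposition}

\begin{proof}
Let $\cA_n$ be the event that the conclusions of Theorem \ref{thm:key} and Lemma \ref{lem:geom} hold on every interval of length $n$, in both directions, and for all starting states with $|u|,|s|\le n^3$. Such an interval uses $n$ distinct columns, so $\P(\cA_n)\to1$. The rest of the proof is deterministic on $\cA_n$.

\emph{Upper bound.} Fix $y_0$ and $\theta>0$, and let
\[
h(y)=\hat I(y_0)+\hat I'(y_0)(y-y_0)+\theta-I(y)\ge\theta .
\]
Start at $\lfloor ny_0\rfloor$ with height $n^{3/2}h(y_0)$ and slope $\sqrt n\,h'(y_0)$. Follow the paths of Theorem \ref{thm:key}$(ii)$ for $K$ turns in each direction. The slopes are $\sqrt n\,(h'+o(1))$, so the heights are $n^{3/2}(h+o(1))$ by Lemma \ref{lem:geom}. We obtain a positive odometer on an interval of $\Z$, stable at its interior sites.

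We now \emph{fold} it, by taking at each site of $\znz$ the minimum over its lifts. Since $h(y+1)-h(y)\to\pm\infty$ as $y\to\pm\infty$, this minimum is attained at an interior site when $K$ is large. As in (P2), the folded odometer is stable on the cycle. By least action, $\bv\le2n^{3/2}(h+o(1))$. Using finitely many points $y_0$, we get $\bv\le2n^{3/2}(U[w]+2\theta)$ for $n$ large.

\emph{Lower bound.} Let $(u_x,s_x)$ be the $\eta$-path of $\bv$, and let $g_n(y)=(s_{\lfloor ny\rfloor}+W(\lfloor ny\rfloor))/\sqrt n$. By the upper bound, Theorem \ref{thm:key}$(i)$ applies from all its states. So $g_n$ is within $o(1)$ of a nonincreasing function on each compact set.

It is also locally bounded. If $g_n(y)\ge B$, the slopes exceed $(B-O(1))\sqrt n$ on $[n(y-1),ny]$, and the height increases by $(B-O(1))n^{3/2}$. For $B$ large this contradicts the upper bound. If $g_n(y)\le-B$, we argue in the same way on $[ny,n(y+1)]$.

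By Helly's theorem and Lemma \ref{lem:geom}, along subsequences $n^{-3/2}u_{\lfloor n\cdot\rfloor}+I$ converges locally uniformly to a concave function, and $g_n$ converges almost everywhere to its derivative. This function is at least $I$, hence at least $\hat I$. With the upper bound, it equals $\hat I$. Since $\hat I'$ is continuous, $g_n\to\hat I'$ locally uniformly. Finally, $\rho-\eta^\infty(x)$ is minus the increment of $s+W$ at $x$, which gives the second convergence.
\end{proof}

\begin{lemma}\label{lem:support}
Let $w(y)=\sigma\mathbf b(y)-ty$ or $w(y)=\sigma\mathbf B(y)-ty$, with $\sigma,t>0$. Almost surely, $Z[w]$ is the support of $\mu[w]$.
\end{lemma}

\begin{proof}
The support is always contained in $Z[w]$. If $y\in Z[w]$ is not in the support, then it lies inside a maximal interval $[y_1,y_3]$ on which $\hat I$ is affine, and $y_1,y_3\in Z[w]$. In the periodic case $y_3-y_1\le1$, because $\mu[w]$ is periodic and nonzero. Choose ordered compact intervals $J_1\ni y_1$, $J_2\ni y$, $J_3\ni y_3$ with rational ends, such that $J_2$ is disjoint from $J_1\cup J_3$, modulo $1$ in the periodic case. Let $Q$ be the maximum on $J_2$ of $I$ minus the concave majorant of the restriction of $I$ to $J_1\cup J_3$. Then $Q=0$.

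Now fix the three intervals. Take a smooth function $\chi$, periodic or compactly supported, equal to $1$ on $J_2$ and to $0$ on $J_1\cup J_3$. Adding $\theta\chi$ to $I$ adds $\theta$ to $Q$. By the Cameron--Martin theorem, it gives an equivalent law for $I$ modulo affine functions. So the law of $Q$ is equivalent to all its translates, and has no atom.
\end{proof}

\subsection{A solvable continuous model}\label{sec:fluid}

Proposition \ref{prop:odo} shows that $\bv=o(n^{3/2})$ near $Z[w]$. To find sites that are never visited, we need points around which the initial configuration has a deficit at every scale. We find them in the divisible sandpile.

Let $N=\lfloor\rho n-t\sqrt n\rfloor$. Take $N$ independent uniform points on $\R/n\Z$, and obtain $\eta$ by rounding them up. Extend $W$ to $\R$ as their counting function minus $\rho y$. We call $Z[W]$ the \emph{free set}, its components the \emph{gaps}, and the components of its complement the \emph{clusters}. The measure $\mu[W]$ is $\rho$ times Lebesgue measure on the free set. A cluster containing $k$ points has length $k/\rho$, since $W$ takes the same value at its two ends. The total free length is thus $f=n-N/\rho\sim t\sqrt n/\rho$.

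This is a dispersion model in the sense of \cite{MV}. For completeness we derive what we need, by the block decomposition of \cite[Section 2.1]{Var}.

\begin{lemma}\label{lem:fluid}
The number $M$ of clusters satisfies $M-1\sim\mathrm{Bin}(N-1,f/n)$. Given the cyclic sequence of clusters, the gap lengths are uniform on the simplex of sum $f$. For $k\le N/2$, the expected number of clusters with $k$ points is at most $C\sqrt n\,k^{-3/2}$.
\end{lemma}

\begin{proof}
Let $c_k\,dy$ be the volume of the $k$-tuples of points that, alone on the line, form a single cluster with left end in $dy$. A partition of the points is the partition into clusters if and only if each part forms a single cluster on its own, and these clusters are disjoint. A given partition with part sizes $k_1,\dots,k_M$ thus has probability
\[
n^{1-N}f^{M-1}\prod_ic_{k_i},
\]
and the gaps are uniform. Taking $N=k$ and letting the length of the circle decrease to $k/\rho$ gives $c_k=(k/\rho)^{k-1}$. The law of $M$ follows, since there are $\binom{N-1}{M-1}N^{N-M}$ forests of $M$ rooted trees on $N$ labeled vertices. Summing over the partitions of the other $N-k$ points, the expected number of clusters with $k$ points is
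\[
\binom Nk\frac{c_k\,f\,(n-k/\rho)^{N-k-1}}{n^{N-1}}=\frac{\rho f}{k}\,\frac{n}{n-k/\rho}\,\P\Big(\mathrm{Bin}\big(N,\tfrac{k}{\rho n}\big)=k\Big)\le C\sqrt n\,k^{-3/2}.\qedhere
\]
\end{proof}

Let $\delta$ be as in Theorem \ref{thm:key}. For a constant $c_1>0$, we say that a site $x$ is \emph{sheltered} if $[x-c_1\log n,x+c_1\log n]$ is free and, for all $y\ge1$, both $[x-y,x]$ and $[x,x+y]$ have free length at least $c_1y^{1/2-\delta/4}$.

\begin{lemma}\label{lem:shelter}
One can choose $c_1$ so that, for every $\theta>0$, with probability tending to $1$ every arc of free length at least $\theta\sqrt n$ contains a sheltered site.
\end{lemma}

\begin{proof}
Call a gap \emph{typical} if, for every power of two $l\ge\log n$, the $l$ nearest clusters on each side have total length at most $r_l=l^{2+\delta}$. By Lemma \ref{lem:fluid}, the sum over clusters of $\min(\text{length},r_l)$ has expectation at most $C\sqrt{nr_l}$. Each cluster is counted for $2l$ gaps. So the expected number of gaps that fail at $l$ is at most $Cl\sqrt{n/r_l}=C\sqrt n\,l^{-\delta/2}$. Summing over $l$, only $o(\sqrt n)$ gaps are not typical, in probability.

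Given the clusters, the gap lengths are i.i.d.\ standard exponential variables multiplied by a common factor. This factor tends to $1/\rho$, since $M/f\to\rho$. With probability tending to $1$, two further properties therefore hold. Any $l\ge C\log n$ consecutive gaps have total length between $l/2$ and $2l/\rho$. Among any $n^{1/4}$ consecutive typical gaps, one is longer than $(\log n)/8$.

An arc of free length $\theta\sqrt n$ then contains at least $c\theta\sqrt n$ gaps, and hence a long typical one. Let $x$ be a site closest to its middle. For $l\ge C\log n$, the free length within distance $Cl^{2+\delta}$ on each side of $x$ is at least $l/2$. Shorter distances are covered by the long gap itself. Since $1/(2+\delta)\ge1/2-\delta/4$, the site $x$ is sheltered.
\end{proof}

\subsection{Sites that are never visited}

By Bernstein's inequality, with probability tending to $1$,
\begin{equation}\label{eq:disc}
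|W(x+y)-W(x)|\le C\big(\sqrt{y\log n}+\log n\big)\qquad\text{for all $x$ and }0\le y\le n .
\end{equation}

\begin{lemma}\label{lem:unvisited}
Fix initial positions that satisfy \eqref{eq:disc} and the hypothesis of Proposition \ref{prop:odo}, and a sheltered site $x=x(n)$. Then $\P(x\in\bH)\to1$.
\end{lemma}

\begin{proof}
We build an $\eta$-path to the right from the state $(0,0)$ at $x$. Let $g=\lceil\sqrt{\log n}\,\rceil$. There is no particle near $x$, so we can follow the greedy path for $g$ steps. Its slopes are nonnegative, and $s_{x+g}\ge qg/2$ with probability tending to $1$. We continue with Theorem \ref{thm:key}$(ii)$ on $[x+y,x+2y]$ for $y=g,2g,4g,\dots$, until half of the cycle is covered. These slabs use fresh columns, and the failure probabilities add up to $o(1)$. The same is true for Lemma \ref{lem:geom} on the intervals $[x,x+2y]$. We then continue for $K$ turns using $\cA_n$. For $g\le y\le Kn$ we have
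\[
s_{x+y}=s_{x+g}+W(x+g)-W(x+y)+O(y^{1/2-\delta})=W(x)-W(x+y)+O(g+y^{1/2-\delta}).
\]

We check that this path is nonnegative. For $g\le y\le c_1\log n$, the first expression is at least $qy/2-O(y^{1/2-\delta})>0$, so there is nothing to prove. For larger $y$, let $F(z)$ be the free length in $[x,x+z]$. The integral of $W$ is tangent at $x$ to its concave majorant, whose derivative decreases by $\rho F(z)$ on $[x,x+z]$. Hence
\[
\int_0^y\big(W(x)-W(x+z)\big)\,dz\ge\rho\int_0^yF(z)\,dz\ge cy\max(\log n,\,y^{1/2-\delta/4}).
\]
By \eqref{eq:disc}, the slopes up to $x+y$ are $O(\sqrt{y\log n})$. By Lemma \ref{lem:geom}, the height $u_{x+y}$ and the cell index $u_{x+y}+s_{x+y}$ differ from the integral on the left by
\[
O\big(yg+y^{3/2-\delta}+y^{1.26}(\log n)^{1/4}\big).
\]
This is negligible compared with the lower bound, so both are positive.

We do the same to the left of $x$, and set $v(x)=0$. The resulting odometer sends no particle to $x$, and $\eta(x)=0$, so it is stable at $x$ too. For $K$ large we can fold it as in the proof of Proposition \ref{prop:odo}. By least action, no particle ever enters $x$.
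\end{proof}

\subsection{Proofs of Theorems \ref{thm:cycle} and \ref{thm:outside} and of Corollary \ref{cor:golf}}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
By Donsker's theorem for empirical processes, $W(n\,\cdot)/\sqrt n\to w_t$. The bridge is the same for all $t$, since the numbers of particles differ by $O(\sqrt n)$. By Skorokhod's representation theorem, we may assume that the convergence is almost sure, and condition on the positions. Then $(i)$ is Proposition \ref{prop:odo}.

By $(i)$, the limit points of $\bH/n$ lie in $Z[w_t]$. Conversely, an open arc that meets $Z[w_t]$ has positive $\mu[w_t]$-measure, by Lemma \ref{lem:support}. The rescaled concave majorants converge, and so do their derivatives. The corresponding arc of $\R/n\Z$ thus has a free length of order $\sqrt n$. By Lemmas \ref{lem:shelter} and \ref{lem:unvisited}, it meets $\bH$ with probability tending to $1$. Covering $Z[w_t]$ by finitely many short arcs proves $(ii)$.

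It follows that $\Sorted(\bH)/n$ converges to the sorted lengths of the components of the complement of $Z[w_t]$. We have $Z[w_t]=Z[y\mapsto\mathbf b(y)-\theta y]$ with $\theta=t/\sqrt{\rho_c}$. As a process in $\theta$, this set does not depend on $\lambda$. So we may identify the limit at $\lambda=\infty$.

There we use the exchangeability argument of \cite[Section 4]{Var} and \cite{MV}. Label the $n$ edges of the cycle in uniform random order, and group them into the arcs between consecutive free sites. By gambler's ruin, a new particle fills the free site between two arcs of lengths $l$ and $l'$ with probability $(l+l')/(2n)$. By induction, given the past groupings, the cyclic order of the arcs is uniform. When there are $M$ arcs, two given ones therefore merge with probability $(l+l')/(n(M-1))$. This is the jump chain of the additive coalescent. Observed when $\theta\sqrt n+O(1)$ arcs remain, sorted and divided by $n$, it converges to $\Exc(\theta)$, jointly for finitely many $\theta$ \cite{AP,Ber00a,CL}. This proves $(iii)$.
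\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:outside}]
By least action, $\bH$ decreases when particles are added. The largest term of $\Exc(\theta)$ tends in probability to $0$ as $\theta\to\infty$, and to $1$ as $\theta\to0$ \cite{CL}. So $(i)$ and $(ii)$ follow from Theorem \ref{thm:cycle}.

For $(iii)$, a stable odometer on the cycle gives an $\eta$-path on $[0,n]$ with $s_n=s_0$, and $W(n)=N-\rho n$. If $W(n)>n^{1/2-\delta}$, this path violates Theorem \ref{thm:key}$(i)$. By a union bound over its first state, with probability tending to $1$ no such odometer is bounded by $\exp(n^\delta/3)$. It remains to replace $\delta$ by $\delta/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:golf}]
This golf model is the case $\lambda=\infty$, where $\eta(x)-1$ is the number of balls at $x$ minus the number of holes. The rescaled function $W$ converges to $w$. The number of holes remaining at $x$ is $1-\eta^\infty(x)$, and it vanishes if $\bv(x)>0$. Proposition \ref{prop:odo} gives the convergence of the counting measure. It also shows that any limit of the set of remaining holes contains the support of $\mu[w]$ and is contained in $Z[w]$. We conclude with Lemma \ref{lem:support} and the identification above.
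\end{proof}

\section{Activated random walk on $\Z$}\label{sec:line}

\subsection{An a priori bound, and the identity $\rho=\rho_c$}\label{sec:apriori}

Let $\eta$ be i.i.d.\ with mean $\rho-\eps$ and bounded fifth moment, where $\eps$ is small. Let $\Xi$ be the smallest power of two, at least $\eps^{-2}$, such that the following holds for every power of two $y\ge\Xi$:
\begin{itemize}
\item $|W(x)+\eps x|\le\eps y/100$ for $|x|\le2y$;
\item the conclusions of Theorem \ref{thm:key} and Lemma \ref{lem:geom} hold on all intervals of length $y$ in $[-2y,2y]$, in both directions, for all starting states with $|u|,|s|\le y^3$.
\end{itemize}
By the Doob and Marcinkiewicz--Zygmund inequalities, the first condition fails with probability at most $C(\eps^2y)^{-5/2}$. Hence
\begin{equation}\label{eq:Xi}
\P(\eps^2\Xi>K)\le CK^{-5/2}.
\end{equation}

Start from the state $(\lceil\eps\Xi^2\rceil,0)$ at $0$, and follow the paths of Theorem \ref{thm:key}$(ii)$ on $[0,\Xi]$, $[\Xi,2\Xi]$, $[2\Xi,4\Xi]$, and so on. Since $\eps y\ge\sqrt y$, the slope at a site $x$ of a piece of length $y$ is within $\eps y/10$ of $\eps x$. The error in Lemma \ref{lem:geom} on this piece is $o(\eps y^2)$ as $\eps\to0$. So the heights on this piece are of order $\eps y^2$, and positive. Doing the same to the left, we obtain a stable odometer on $\Z$. Therefore
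\begin{equation}\label{eq:apriori}
\bv(x)\le C\eps(\Xi+|x|)^2\qquad\text{for all }x .
\end{equation}

For Poisson configurations, this shows that $\rho_c\ge\rho$. Now take a Poisson configuration with mean larger than $\rho$, and suppose that $\bv$ is finite. Apply Theorem \ref{thm:key}$(i)$ and the Borel--Cantelli lemma to each of the countably many states at $0$. With the law of large numbers, we find that the slopes of $\bv$ tend to $-\infty$. This is impossible for a stationary sequence. Hence $\rho_c=\rho$.

\subsection{Proof of Theorem \ref{thm:line}}

\paragraph{Convergence in distribution.}
Let $n=\lfloor\eps^{-2}\rfloor$. By Donsker's theorem, $W(\lfloor n\,\cdot\rfloor)/\sqrt n\to w$, and we may assume that the convergence is almost sure. We follow the proof of Proposition \ref{prop:odo}. For the upper bound, the path along $h$ is built on $[-Kn,Kn]$ as before, with $Kn$ a power of two. By \eqref{eq:Xi}, we have $\Xi\le Kn$ with probability close to $1$ when $K$ is large. Instead of folding the path, we continue it to infinity on dyadic intervals, as in Section \ref{sec:apriori}. Since $s+W=O(\sqrt n)$ at $\pm Kn$, with a constant that does not depend on $K$, the continuation stays positive for $K$ large. The lower bound, and the convergence of the final configuration to $\mu[w]$, only involve compact sets and are unchanged.

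By \eqref{eq:Xi} and \eqref{eq:apriori}, the variables $\eps^3\bv(0)$ are uniformly integrable. It remains to show that $\E\,U[w](0)=\sigma^4/12$.

\paragraph{The block containing the origin.}
Let $w_\theta(y)=\sigma\mathbf B(y)-\theta y$. By Brownian scaling, $\E\,U[w_\theta](0)=c_*\sigma^4\theta^{-3}$ for a finite constant $c_*$. We now take $\sigma=1$.

Consider the golf model on $\Z$ in which each site holds a ball with probability $(1-\eps)/2$, and a hole otherwise. By \cite[Section 3.6]{Var}, its remaining holes are those of the case $\lambda=\infty$ with $\eta(x)\in\{0,2\}$. As in Corollary \ref{cor:golf}, their set, multiplied by $\eps^2$, converges locally to $Z[w_1]$. By \cite[Theorem 1.8]{Var}, the block containing the origin has size $2k$ with probability proportional to
\[
\frac{2k+1}{k+1}\binom{2k}{k}\Big(\frac{1-\eps^2}{4}\Big)^k,
\]
and the origin is uniform in it, by translation invariance. By Stirling's formula, the size of this block multiplied by $\eps^2$ converges to the square of a standard Gaussian variable $G$. So $0$ lies almost surely in a component $(-a,b)$ of the complement of $Z[w_1]$. Its length has the law of $G^2$, and $0$ is uniform in it. In particular,
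\[
\E[ab]=\E[G^4]/6=1/2 .
\]

\paragraph{The constant.}
Let $I_\theta(y)=\int_0^yw_\theta$. We have
\[
U[w_\theta](0)=\sup_{y,z>0}\frac{zI_\theta(-y)+yI_\theta(z)}{y+z}.
\]
Each term is affine in $\theta$, with slope $-yz/2$. At $\theta=1$ the supremum is attained at $(y,z)=(a,b)$. Hence $U[w_\theta](0)\ge U[w_1](0)-(\theta-1)ab/2$. Taking expectations,
\[
c_*\theta^{-3}\ge c_*-(\theta-1)/4\qquad\text{for all }\theta>0,
\]
with equality at $\theta=1$. Comparing derivatives there gives $c_*=1/12$. \qed

\appendix

\section{Proof of Lemma \ref{lem:geom}}

Let $F_{x,y}=R_y\circ\dots\circ R_{x+1}$ and $j=y-x$. For $d\ge0$, the difference $F_{x,y}(u+d)-F_{x,y}(u)$ is the $j$th generation of a critical geometric Galton--Watson process started from $d$ individuals. One individual has descendants in this generation with probability $1/(j+1)$, and their number is then geometric with mean $j+1$. Let $K=n^{0.001}$. By Bernstein's inequality and a union bound, with probability at least $1-C\exp(-n^c)$,
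\begin{equation}\label{eq:GW}
|F_{x,y}(u+d)-F_{x,y}(u)-d|\le K\big(\sqrt{j|d|}+j\big)
\end{equation}
for all $0\le x<y\le n$ and $|u|,|d|\le n^{20}$. We work on this event. By induction on the length of the trajectory, all the heights that appear below are in this range.

For a trajectory as in the lemma and a subinterval $[x',y']$, let
\[
e(x',y')=u_{y'}-F_{x',y'}(u_{x'})-\sum_{x'\le z<y'}s_z .
\]
Let $E_i$ be the maximum of $|e(x',y')|/(2^i\sqrt B)$ over the subintervals of length at most $2^i$. Since $R_{z+1}(u_z+s_z)\le u_{z+1}\le R_{z+1}(u_z+s_z+1)$, we have $E_0\le4K$.

Split a subinterval of length at most $2^{i+1}$ at its middle $z$. Then $u_z=F_{x',z}(u_{x'})+d$ with $|d|\le2^iB(1+E_i)$. Applying \eqref{eq:GW} to $F_{z,y'}$ gives
\[
|e(x',y')|\le|e(x',z)|+|e(z,y')|+2^{i+1}K\sqrt{B(1+E_i)} .
\]
Thus $E_{i+1}\le E_i+K\sqrt{1+E_i}$, and $E_i\le CK^2(i+1)^2$. Finally, $F_{x,y}(0)=0$ and \eqref{eq:GW} give $|F_{x,y}(u_x)-u_x|\le2Kn\sqrt B$. The total error is at most $CK^2(\log n)^2\,n\sqrt B$, which is less than $n^{1.01}\sqrt B$ for $n$ large. \qed

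\end{document}
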